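\documentclass[11pt,oneside]{amsbook}
\usepackage{amssymb}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Mb}{\mathbf{M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Inverse Scattering Theory for NMR Pulses of Finite Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\chapter{Introduction}

To design a selective pulse in nuclear magnetic resonance (NMR) is to invert the map $\TT$ that sends a pulse to the magnetization profile it produces. This map is the scattering transform of the focusing Zakharov-Shabat (ZS) system. Magland \cite{Mag} inverted $\TT$, and its discrete analogue for hard pulses, for reflection coefficients with one Sobolev derivative and finitely many bound states. In this paper we remove both restrictions. We determine which profiles are produced by pulses of finite energy, and we parameterize \textit{all} the finite energy pulses that produce a given profile. The list of bound states is replaced by an inner function, and the norming constants by an element of an abelian group.

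The discrete transform is also known as the $SU(2)$ nonlinear Fourier series. Tsai \cite{Tsai} developed its $\ell^2$ theory, inverted it on a half line, and treated rational and soliton data on the whole line. Alexis, Lin, Mnatsakanyan, Thiele and Wang \cite{ALMTW}, extending \cite{AMT}, inverted it whenever the function $a$ defined below is outer; see also \cite{ABOT,AT}. In NMR terms this is the minimum energy hard pulse.

In the continuum, Beals and Coifman \cite{BC} treated generic potentials, and Zhou \cite{Zhou} allowed spectral singularities for well localized potentials. Half line problems are studied in \cite{DS,FKRS}, and a self-adjoint $L^2$ analogue in \cite{SW}. Recently Bilman, Laurens and Miller \cite{BLM} showed that certain $L^2$ potentials have $a=e^{-i\beta/\xi}$, a singular inner function, and pointed out that the standard inverse scattering transform does not apply to them. To our knowledge, neither the range nor the fibers of the whole line transform had been determined on $\ell^2$ or on $L^2$.

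This chapter states the main results, and Chapter 2 proves the parameterization. Chapter 3 treats pulses of finite rephasing time or duration, characterizes the integrable pulses, and proves that the parameterization is continuous in both directions. It also shows that our data linearize the focusing nonlinear Schr\"odinger equation on all of $L^2(\RR)$.

\section{The selective excitation transform}

A pulse $\omega:\RR\to\CC$ has \textit{potential} $q=-\frac i2\omega^*$ and \textit{energy} $E_\omega=\int|\omega|^2=4\int|q|^2$. Write $w^t=e^{2i\xi t}$, and for $s\le t$ let $Y(t,s)$ solve
\begin{equation}\label{eq:Y}
\partial_tY=\begin{bmatrix}0&q(t)\\-q^*(t)&2i\xi\end{bmatrix}Y,\qquad Y(s,s)=I.
\end{equation}
If $q$ is supported in $[s,t]$, define functions $a,b$ of $\xi\in\RR$ by
\begin{equation}\label{eq:ab}
Y(t,s)e_1=(a,\;w^tb)^T.
\end{equation}
As shown in \cite{Mag}, the profile $\Mb=\TT\omega$ at frequency $2\xi$ and the \textit{reflection coefficient} $r$ are
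\begin{equation}\label{eq:M}
\Mb=(2\re a^*b,\;2\im a^*b,\;|a|^2-|b|^2)^T,\qquad r=\frac ba=\frac{\Mb_x+i\Mb_y}{1+\Mb_z}.
\end{equation}
For $q\in L^2(\RR)$, the functions $a-1$ and $b$ of the truncations of $q$ converge in $L^2$ (Proposition \ref{pro:forward}). This defines $a$, $b$ and $\TT\omega$ for every pulse of finite energy. If $q$ is also integrable, the convergence is uniform and the definition is the classical one.

\section{The discrete selective excitation transform}

Let $\Omega=\sum\omega_j\delta(t-j\Delta)$ be a hard pulse, with flip angles $|\omega_j|<\pi$. Its potential is the sequence $\gamma_j=-i\frac{\omega_j^*}{|\omega_j|}\tan\frac{|\omega_j|}2$, and \textit{finite energy} means $\gamma\in\ell^2(\ZZ)$. Now $w$ is a variable on $S^1$, times are integers, and $Y(t,s)=Y_{t-1}\cdots Y_s$, where
\begin{equation}\label{eq:Yd}
Y_j=\kappa_j\begin{bmatrix}1&\gamma_j\\-\gamma_j^*w&w\end{bmatrix},\qquad\kappa_j=(1+|\gamma_j|^2)^{-1/2}.
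\end{equation}
Equations \eqref{eq:ab} and \eqref{eq:M}, followed by the same limit, define $a$, $b$, $r$ and $\TT^{\rm disc}\Omega$.

\section{Bound state data}

Let $(X,\Lambda)$ be $(\HH,\RR)$ in the continuum case and $(\DD,S^1)$ in the discrete case. The symbols $H^p$ denote Hardy spaces of $X$. Functions in $H^\infty$ are \textit{coprime} if they have no nonconstant common inner divisor.

An inner function $\theta$ on $\DD$ is \textit{admissible} if $\theta(0)>0$. An inner function on $\HH$ is \textit{admissible} if
\begin{equation}\label{eq:theta}
\theta(\xi)=\prod_k\frac{\xi-\xi_k}{\xi-\xi_k^*}\;\exp\Big(\frac i\pi\int\frac{d\sigma(x)}{x-\xi}\Big),
\end{equation}
where $\xi_k\in\HH$, $\sum\im\xi_k<\infty$, and $\sigma$ is a finite positive singular measure.

Let $\NN(\theta)$ be the set of formal quotients $f/g$, where $f,g\in H^\infty$ are each coprime to $\theta$, with the convention
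\[
f/g=f'/g'\iff fg'-f'g\in\theta H^\infty.
\]
This is an abelian group, whose elements we call \textit{norming classes}. By \textit{bound state data} we mean any pair $(\theta,c)$ with $\theta$ admissible and $c\in\NN(\theta)$.

Every pulse of finite energy has bound state data. Here $\theta$ is the inner factor of $a$, and $c=f/g$ is the unique class with
\begin{equation}\label{eq:c}
g\phi_0-f\psi_0\in\theta H^\infty,
\end{equation}
where $\phi_0,\psi_0$ are the Jost columns of Section \ref{sec:forward}. At a zero $\xi_k$ of $a$ this reads $\phi_0(\xi_k)=c(\xi_k)\psi_0(\xi_k)$, so $c(\xi_k)$ is the norming constant $C_k'$ of \cite{Mag}. If $\theta$ is a Blaschke product with simple zeros, even infinitely many, then a norming class is an \textit{arbitrary} sequence of nonzero numbers (Proposition \ref{pro:blaschke}).

\section{Main results: continuum theory}

\begin{thm}\label{thm:cont}
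Let $\Mb:\RR\to S^2$ be a measurable profile with reflection coefficient $r$.\\
(a) There is a pulse of finite energy with $\TT\omega=\Mb$ if and only if
\begin{equation}\label{eq:szego}
\log(1+|r|^2)\in L^1(\Lambda).
\end{equation}
In that case $\omega\mapsto(\theta,c)$ is a bijection from the set of all such pulses onto the set of all bound state data.\\
(b) Assume \eqref{eq:szego}. One of these pulses vanishes for $t>\rho$ if and only if $w^\rho r=B/A$, where $A,B\in H^\infty$ and the inner factor of $A$ is admissible. That pulse is unique.\\
(c) One of these pulses is supported in $[\rho-T,\rho]$ if and only if $w^\rho r=B/A$, where $|A|^2+|B|^2=1$ and $A-1$, $B$ are $L^2$ functions with Fourier transforms supported in $[0,2T]$.
\end{thm}

\begin{cor}\label{cor:cont}
The map $q\mapsto(a-1,b)$ sends $L^2(\RR)$ onto the set of all pairs in $H^2\times L^2(\RR)$ with $|a|^2+|b|^2=1$, and
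\[
\|a-1\|_2^2+\|b\|_2^2=\pi\|q\|_2^2.
\]
The fiber over a pair is in bijection with $\NN(\theta)$. It is a single point if $a$ is outer, and is infinite otherwise.
\end{cor}

\section{Main results: discrete theory}

\begin{thm}\label{thm:disc}
Let $\Mb:S^1\to S^2$ be a measurable profile with reflection coefficient $r$.\\
(a) There is a hard pulse of finite energy with $\TT^{\rm disc}\Omega=\Mb$ if and only if \eqref{eq:szego} holds. In that case $\Omega\mapsto(\theta,c)$ is a bijection from the set of all such hard pulses onto the set of all bound state data.\\
(b) One of these vanishes for $j\ge\rho$ if and only if $w^\rho r=B/A$ with $A,B\in H^\infty$ and $A(0)>0=B(0)$. That hard pulse is unique.\\
(c) One of these is supported in $\rho-T\le j<\rho$ if and only if, in addition, $A$ and $B$ can be chosen to be polynomials of degree at most $T$ with $|A|^2+|B|^2=1$.
\end{thm}

Thus the $SU(2)$ nonlinear Fourier series maps $\ell^2(\ZZ)$ \textit{onto} the pairs with $a\in H^\infty$, $a(0)>0$ and $|a|^2+|b|^2=1$, and its fibers are the groups $\NN(\theta)$. The existence criterion in (a) follows from \cite{ALMTW}, and (b) and (c) are essentially in \cite{Tsai,PLNM}. The new assertion in Theorem \ref{thm:disc} is the bijection.

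\section{Energy formulas}

\begin{thm}\label{thm:energy}
The pulse with data $(r,\theta,c)$, where $\theta$ is given by \eqref{eq:theta}, has
\[
E_\omega=\frac4\pi\int_\RR\log(1+|r|^2)\,d\xi+16\sum_k\im\xi_k+\frac8\pi\sigma(\RR).
\]
The hard pulse with data $(r,\theta,c)$ has
\[
\sum_j\log(1+|\gamma_j|^2)=\frac1{2\pi}\int_0^{2\pi}\log(1+|r(e^{ix})|^2)\,dx-2\log\theta(0).
\]
\end{thm}

Trace formulas of this kind are known \cite{FT,KT,Tsai}. The theorems above show that every term can be prescribed freely. For example, every finite singular measure $\sigma$ comes from a pulse that has $r=0$ and no eigenvalues.

\chapter{Scattering theory}

We treat the two cases together where possible, writing $q$ for either kind of potential. The norm $\|\cdot\|$ is that of $L^2(\Lambda)$, with normalized measure on $S^1$. A dagger denotes conjugate transpose, and $\adj$ denotes the adjugate matrix.

\section{Preliminaries}

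We use Beurling's theorem and the canonical factorization of $H^\infty$ functions \cite{Gar}. By conformal invariance, the first three lemmas need only be proved for $X=\DD$.

\subsection{Divisibility}

Call a column $\phi=(\phi_1,\phi_2)^T\in H^\infty$ \textit{primitive} if its entries are coprime and $|\phi|=1$ almost everywhere on $\Lambda$. Then $|\phi|\le1$ in $X$.

\begin{lem}\label{lem:div}
Let $d_1,\dots,d_n\in H^\infty$ be coprime and let $F\in L^\infty$. If every $d_kF$ is in $H^\infty$, then $F\in H^\infty$.
\end{lem}

\begin{proof}
By Beurling's theorem $\sum d_kH^2$ is dense in $H^2$. Hence $FH^2\subset H^2$.
\end{proof}

In particular, a factor coprime to $\theta$ can be cancelled from a congruence modulo $\theta H^\infty$. It follows that products of functions coprime to $\theta$ are coprime to $\theta$, and that $\NN(\theta)$ is a well defined group. Also,
\begin{equation}\label{eq:prop}
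\phi,\phi'\text{ primitive and }\det[\phi,\phi']=0\quad\Longrightarrow\quad\phi'=\lambda\phi\text{ with }\lambda\text{ constant}.
\end{equation}
Indeed, $\phi'=\lambda\phi$ with $|\lambda|=1$ on $\Lambda$, and the lemma puts both $\lambda$ and $\lambda^*$ in $H^\infty$.

The next lemma is familiar from the theory of $C_0$ operators \cite{Ber}. In that theory, quotients modulo $\theta$ were used by Sarason \cite{Sar} to describe unbounded commutants.

\begin{lem}\label{lem:generic}
If $\phi$ is primitive and $\theta$ is inner, then $\phi_1+\lambda\phi_2$ is coprime to $\theta$ for all but countably many $\lambda\in\CC$.
\end{lem}

\begin{proof}
Let $\theta_\lambda$ be the greatest common inner divisor of $\theta$ and $\phi_1+\lambda\phi_2$. The $\theta_\lambda$ are pairwise coprime, so any finite product of them divides $\theta$. If $\theta(\zeta)\ne0$, then $\sum_\lambda-\log|\theta_\lambda(\zeta)|\le-\log|\theta(\zeta)|<\infty$. So only countably many $\theta_\lambda$ are nonconstant.
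\end{proof}

\subsection{Unitary frames}

The following lemma takes the place of the Marchenko equation. The use of invariant subspaces for such factorizations goes back to \cite{SeW}; see also \cite{TT}.

\begin{lem}\label{lem:frame}
Let $v_1,\dots,v_n\in L^\infty(\Lambda,\CC^2)$. Suppose that the functions $d_{jk}=\det[v_j,v_k]$ are in $H^\infty$ and, taken together, are coprime. Then there is a measurable $U:\Lambda\to SU_2$ with every $Uv_j\in H^\infty$. It is unique up to a constant left factor in $SU_2$.
\end{lem}

\begin{proof}
Let $W$ be the closure of $\sum v_jH^2$ in $L^2(S^1,\CC^2)$. Then $wW\subset W$, and $\det[x,y]\in H^1$ for all $x,y\in W$. If $x\in\bigcap_mw^mW$, then every $\det[x,v_j]$ lies in $\bigcap_mw^mH^1=\{0\}$. Some $d_{jk}$ is nonzero almost everywhere, so $x=0$.

The Beurling-Lax-Halmos theorem \cite{Hel} says that a closed subspace with $wW\subset W$ and $\bigcap w^mW=\{0\}$ equals $VH^2(\CC^k)$, where $V$ is a $2\times k$ matrix function that is isometric almost everywhere. Here $k=2$, again because some $d_{jk}\neq0$. The columns of $V$ lie in $W$, so $\det V$ is inner. Since $V^{-1}v_j\in H^\infty$, the function $\det V$ divides every $d_{jk}$, and so it is constant. Multiply $V$ by a scalar to make $\det V=1$, and put $U=V^{-1}$.

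If $U'$ is another solution and $C=U'U^{-1}$, then
\[
d_{jk}C=[U'v_j,U'v_k]\adj[Uv_j,Uv_k]\in H^\infty.
\]
By Lemma \ref{lem:div}, $C\in H^\infty$. Then $C^\dagger=\adj C\in H^\infty$ too, so $C$ is constant.
\end{proof}

\subsection{The reflection coefficient}

A \textit{scattering pair} is a pair $(a,b)$ with $a\in H^\infty$ and $|a|^2+|b|^2=1$ on $\Lambda$, such that $a(0)>0$ (discrete case) or $a-1,b\in L^2$ (continuum case). For $r$ satisfying \eqref{eq:szego}, let $a_r$ be the outer function of modulus $(1+|r|^2)^{-1/2}$, normalized by $a_r(0)>0$ or by
\[
a_r(\xi)=\exp\Big(\frac i{2\pi}\int\frac{\log(1+|r(x)|^2)}{x-\xi}\,dx\Big).
\]

\begin{lem}\label{lem:pairs}
The map $(r,\theta)\mapsto(a,b)=(\theta a_r,\,r\theta a_r)$ is a bijection from the pairs with \eqref{eq:szego} and $\theta$ admissible onto the scattering pairs. In the continuum case
\begin{equation}\label{eq:trace}
\lim_{y\to\infty}2y(1-a(iy))=\frac1\pi\int\log(1+|r|^2)+4\sum\im\xi_k+\frac2\pi\sigma(\RR).
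\end{equation}
\end{lem}

\begin{proof}
The discrete case is the canonical factorization. In the continuum, let $a\in H^\infty$ and $|a|^2+|b|^2=1$. Then $|a-1|^2+|b|^2=2\re(1-a)$, so the Poisson formula and monotone convergence give
\begin{equation}\label{eq:poisson}
\lim_{y\to\infty}2y\re(1-a(iy))=\frac1\pi\big(\|a-1\|^2+\|b\|^2\big)\in[0,\infty].
\end{equation}
If $a=\theta a_r$, dominated convergence gives \eqref{eq:trace}. Then \eqref{eq:poisson} is finite and $(a,b)$ is a scattering pair.

Conversely, suppose \eqref{eq:poisson} is finite. Then $a(iy)\to1$ and $-y\log|a(iy)|$ stays bounded. By the canonical factorization, for some $\alpha\ge0$ and some singular measure $\sigma\geq0$,
\[
-\log|a(iy)|=\alpha y+\frac12\sum_k\log\Big(1+\frac{4y\im\xi_k}{|iy-\xi_k|^2}\Big)+\frac y\pi\int\frac{d\sigma-\log|a|\,dx}{x^2+y^2}.
\]
Fatou's lemma shows that $\alpha=0$ and that $\sum\im\xi_k$, $\sigma(\RR)$ and $\int\log|a|$ are finite. So $a$ is a constant multiple of $\theta a_r$, with $\theta$ as in \eqref{eq:theta}. The constant is $1$ because $a(iy)\to1$.
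\end{proof}

\subsection{Norming constants}

\begin{prop}\label{pro:blaschke}
Let $\theta$ be a Blaschke product with distinct zeros $\zeta_k$ of orders $d_k$. Taking Taylor polynomials at the $\zeta_k$ identifies $\NN(\theta)$ with the set of all sequences of polynomials $p_k$ with $\deg p_k<d_k$ and $p_k(\zeta_k)\ne0$.
\end{prop}

\begin{proof}
A function is coprime to $\theta$ exactly when it vanishes at no $\zeta_k$. It is divisible by $\theta$ exactly when it vanishes to order $d_k$ at each $\zeta_k$. So the map is well defined and injective.

Given $(p_k)$, choose $P_k\in H^\infty$ with Taylor polynomial $p_k$ at $\zeta_k$. Let $\theta_k$ be $\theta$ with the zero $\zeta_k$ removed entirely. Choose $\varepsilon_k>0$ with $\sum\varepsilon_k(1+\|P_k\|_\infty)<\infty$, and put $f=\sum\varepsilon_kP_k\theta_k$ and $g=\sum\varepsilon_k\theta_k$. At $\zeta_k$, every term but the $k$th vanishes to order $d_k$. Hence $f/g$ is a norming class with the required Taylor polynomials.
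\end{proof}

\section{Forward scattering}\label{sec:forward}

The matrix $Y(t,s)$ is analytic and contractive in $X$, unitary on $\Lambda$, and has determinant $w^{t-s}$. We claim that
\begin{equation}\label{eq:planch}
\|Y(t,s)e_1-e_1\|^2=\pi\int_s^t|q|^2\qquad\text{or}\qquad2-2\prod_{s\le j<t}\kappa_j,
\end{equation}
in the two cases respectively. Let $A_t$ be the upper left entry of $Y(t,s)$. In the discrete case $A_t(0)=\prod\kappa_j$, which gives the claim. In the continuum, \eqref{eq:Y} at $\xi=iy$ gives
\[
2y(1-A_t)=\iint_{s<u'<u<t}2y\,e^{-2y(u-u')}q(u)q^*(u')A_{u'}\,du'\,du.
\]
Since $|A_{u'}|\le1$, Young's inequality gives
\begin{equation}\label{eq:young}
|1-A_t(iy)|\le\|q\|_2^2/2y.
\end{equation}
So $A_{u'}\to1$ uniformly as $y\to\infty$. The kernel is an approximate identity, so the double integral tends to $\int_s^t|q|^2$. Now \eqref{eq:poisson} gives the claim.

The \textit{Jost columns} are
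\[
\phi_t=\lim_{s\to-\infty}Y(t,s)e_1,\qquad\psi_t=\lim_{s\to+\infty}\adj Y(s,t)\,e_2.
\]
In the notation of \cite{Mag} they are $(A_{-,t},B_{-,t})^T$ and $(-B_{+,t}^*,A_{+,t}^*)^T$. Time reversal exchanges them. Put $\tilde q(t)=q^*(-t)$ and $\epsilon=1$ in the continuum, and $\tilde\gamma_j=\gamma_{-1-j}^*$ and $\epsilon=w$ in the discrete case. From \eqref{eq:Y} and \eqref{eq:Yd},
\begin{equation}\label{eq:rev}
\tilde Y(-s,-t)=J\,\adj Y(t,s)\,J^{-1},\qquad\tilde\phi_{-t}=J\psi_t,\qquad J=\begin{bmatrix}0&1\\\epsilon&0\end{bmatrix}.
\end{equation}
Call a column $\phi$ \textit{normalized} if $\phi(iy)\to e_1$ as $y\to\infty$ (continuum case), or if $\phi(0)$ is a positive multiple of $e_1$ (discrete case).

\begin{prop}\label{pro:forward}
Let $q$ have finite energy. After subtracting $e_1$ and $e_2$, the limits defining $\phi_t$ and $\psi_t$ exist in $H^2$. Moreover:\\
(i) $\phi_t=Y(t,s)\phi_s$ and $\psi_s=\adj Y(t,s)\psi_t$ for $s\le t$;\\
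(ii) $\|\phi_t-e_1\|^2$ and $\|\psi_t-e_2\|^2$ equal the right side of \eqref{eq:planch} for the intervals $(-\infty,t)$ and $[t,\infty)$;\\
(iii) $\phi_t$ and $\psi_t$ are primitive, and $\phi_t$ is normalized;\\
(iv) the pairs of the truncations of $q$ converge in $L^2$ to a scattering pair $(a,b)$, with
\[
\det[\phi_t,\psi_t]=a,\qquad\psi_t^\dagger\phi_t=w^tb,
\]
and $\|a-1\|^2+\|b\|^2=\pi\|q\|_2^2$ or $a(0)=\prod\kappa_j$, respectively.
\end{prop}

\begin{proof}
By \eqref{eq:rev} it suffices to prove (i)--(iii) for $\phi_t$. For $s'<s\le t$, unitarity gives
\[
\|Y(t,s')e_1-Y(t,s)e_1\|=\|Y(s,s')e_1-e_1\|,
\]
which tends to $0$ as $s\to-\infty$ by \eqref{eq:planch}. This gives the limit, (i), (ii), the normalization, and $|\phi_t|=1$ on $\Lambda$.

Let an inner function $h$ divide both entries of $\phi_t$. Since $\phi_t$ is normalized, $h$ is coprime to $w^{t-s}$ for $s<t$. From $w^{t-s}\phi_s=\adj Y(t,s)\phi_t$ we see that $h$ divides $\phi_s$. So $|h(\zeta)|\ge|\phi_s(\zeta)|$ for $\zeta\in X$, and the right side tends to $1$ as $s\to-\infty$. Hence $h$ is constant.

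For truncations, the identities in (iv) follow from \eqref{eq:ab} and \eqref{eq:planch}. They pass to the limit because the Jost columns are bounded and converge in $L^2$.
\end{proof}

\begin{lem}\label{lem:weak}
Let $q_n\to q$ weakly in $L^2$ or $\ell^2$, and fix $\zeta\in X$ and $v\in\CC^2$. Suppose that for each integer $N>0$ there are vectors $v_n$ with $|v_n|\le1$ and $Y^{q_n}(0,-N)v_n\to v$ at $\zeta$. Then $\det[v,\phi_0^q(\zeta)]=0$.
\end{lem}

\begin{proof}
We have $Y^{q_n}(0,-N)\to Y^q(0,-N)$ at $\zeta$. In the discrete case this is clear. In the continuum, the functions $t\mapsto Y^{q_n}(t,-N)$ are bounded and uniformly H\"older on $[-N,0]$, and any uniform limit of them solves the integral form of \eqref{eq:Y}.

Hence $v=Y^q(0,-N)v'$ for some $|v'|\le1$. So $\det[v,\phi_0^q]=w^N\det[v',\phi^q_{-N}]$ at $\zeta$, which tends to $0$ as $N\to\infty$.
\end{proof}

\section{The factorization problem}

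A \textit{factorization} of a scattering pair $(a,b)$ is a pair of primitive columns with $\det[\phi,\psi]=a$ and $\psi^\dagger\phi=b$. For unit vectors these two equations say that
\begin{equation}\label{eq:U}
[\phi,\psi]=U\begin{bmatrix}a&0\\b&1\end{bmatrix},\qquad U=\begin{bmatrix}\psi_2^*&\psi_1\\-\psi_1^*&\psi_2\end{bmatrix}\in SU_2.
\end{equation}
Two factorizations are \textit{equivalent} if they differ by a constant left factor in $SU_2$. At most one member of an equivalence class has $\phi$ normalized. We will use the following identity, valid for every row $\ell=(\ell_1,\ell_2)$:
\begin{equation}\label{eq:row}
(\ell\psi)\phi-(\ell\phi)\psi=a\,(\ell_2,-\ell_1)^T.
\end{equation}

\begin{thm}\label{thm:fact}
Let $(a,b)$ be a scattering pair with $a=\theta a_r$. Each factorization determines a unique $c=f/g\in\NN(\theta)$ with $g\phi-f\psi\in\theta H^\infty$. This gives a bijection from the equivalence classes of factorizations onto $\NN(\theta)$.
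\end{thm}

\begin{proof}
Write $\equiv$ for congruence modulo $\theta H^\infty$. By Lemma \ref{lem:generic}, choose $\ell=(1,\lambda)$ so that $f=\ell\phi$ and $g=\ell\psi$ are coprime to $\theta$. Then $g\phi\equiv f\psi$ by \eqref{eq:row}. If also $g'\phi\equiv f'\psi$, then $(fg'-f'g)\psi\equiv0$, so $fg'\equiv f'g$ by Lemma \ref{lem:div}. Conversely, if $f'/g'=f/g$, then $g(g'\phi-f'\psi)\equiv0$ and we may cancel $g$. So $c$ is well defined, and the congruence holds for each of its representations.

Now fix any $c=f/g$, and put
\[
v_1=(a,b)^T,\qquad v_2=e_2,\qquad v_3=\theta^{-1}(gv_1-fv_2).
\]
The determinants
\[
\det[v_1,v_2]=\theta a_r,\qquad\det[v_3,v_2]=ga_r,\qquad\det[v_1,v_3]=-fa_r
\]
are in $H^\infty$ and coprime. For a factorization with class $c$, the matrix $U$ in \eqref{eq:U} sends $v_1,v_2,v_3$ into $H^\infty$. By Lemma \ref{lem:frame}, any two such factorizations are equivalent.

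For existence, take $U$ from Lemma \ref{lem:frame} and set $\phi=Uv_1$ and $\psi=Uv_2$. Then \eqref{eq:U} holds, and $g\phi-f\psi=\theta Uv_3\equiv0$. A common inner divisor of the entries of $\phi$ divides $\det[\phi,\psi]=\theta a_r$ and $\det[\phi,Uv_3]=-fa_r$, so it is constant. The same argument with $g$ shows that $\psi$ is primitive.
\end{proof}

By Proposition \ref{pro:forward}, $(\phi_0,\psi_0)$ is a factorization of the pair of $q$. This justifies definition \eqref{eq:c}. Note that $w^t$ defines an element of $\NN(\theta)$ for every $t$, because an admissible $\theta$ is coprime to $w^{|t|}$.

\begin{cor}\label{cor:unique}
If $q$ has data $(a,b,c)$, then $(\phi_t,\psi_t)$ is the normalized factorization of $(a,w^tb)$ with class $w^tc$. The data determine $q$.
\end{cor}

\begin{proof}
For $t\geq0$, multiplying \eqref{eq:c} by $Y(t,0)$ gives $g\phi_t\equiv w^tf\psi_t$. For $t<0$, multiplying by $\adj Y(0,t)$ gives $w^{-t}g\phi_t\equiv f\psi_t$. By Theorem \ref{thm:fact}, the data determine $\phi_t=(A_t,B_t)^T$ for all $t$.

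In the discrete case $\gamma_j^*=-B_{j+1}'(0)/A_{j+1}(0)$. In the continuum $q^*A_t=2i\xi B_t-\partial_tB_t$ for almost every $t$, and $A_t(iy)\neq0$ for large $y$ by \eqref{eq:young}.
\end{proof}

\section{Proof of the main result: discrete case}

\textbf{Proof of Theorem \ref{thm:disc}(a):} Condition \eqref{eq:szego} is necessary by Proposition \ref{pro:forward} and Lemma \ref{lem:pairs}. Injectivity is Corollary \ref{cor:unique}.

Given $(r,\theta,c)$, Lemma \ref{lem:pairs} and Theorem \ref{thm:fact} provide a factorization $(\phi,\psi)$ with class $c$. Since $a(0)\ne0$, we have $\phi(0)\neq0$, so we may take $\phi$ normalized. Then $\psi_2(0)=a(0)/\phi_1(0)>0$, so $J\psi$ is also primitive and normalized. Apply Lemma \ref{lem:halfd} below to $\phi$ and to $J\psi$, and reverse the second sequence using \eqref{eq:rev}. Together the two halves form a sequence with $\phi_0=\phi$ and $\psi_0=\psi$. It has the prescribed data. \qed

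\medskip
The lemma is Tsai's half line theorem \cite{Tsai}. We include the layer stripping proof.

\begin{lem}\label{lem:halfd}
Every normalized primitive column $\phi$ on $\DD$ equals $\phi_0$ for some $\gamma\in\ell^2$ supported in $j<0$.
\end{lem}

\begin{proof}
Write $\phi=(A,B)^T$ and set $\gamma_{-1}^*=-B'(0)/A(0)$. The column
\[
Y_{-1}^{-1}\phi=\kappa_{-1}\big(A-\gamma_{-1}B/w,\;\gamma_{-1}^*A+B/w\big)^T
\]
is in $H^\infty$, has length one on $S^1$, and equals $(A(0)/\kappa_{-1})e_1$ at $0$. Iterating, we get $\phi=Y(0,-N)\phi^{(N)}$ with $|\phi^{(N)}|\le1$, and so $\prod_{-N\le j<0}\kappa_j\ge A(0)$. Hence $\gamma\in\ell^2$. Lemma \ref{lem:weak}, applied to a constant sequence, gives $\det[\phi,\phi_0]=0$. By \eqref{eq:prop} and the normalization, $\phi=\phi_0$.
\end{proof}

\section{Proof of the main result: continuum case}

\textbf{Proof of Theorem \ref{thm:cont}(a):} Necessity and injectivity follow as before. Given $(r,\theta,c)$, let $(\phi,\psi)$ be a factorization with class $c$. By \eqref{eq:trace}, both $|\phi(iy)|$ and $|\psi(iy)|$ are at least $|a(iy)|=1-O(1/y)$.

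Apply Lemma \ref{lem:halfc} below to $\phi$ and to $J\psi$, and use \eqref{eq:rev}. We obtain $q\in L^2(\RR)$ and $C,C'\in SU_2$ with $C\phi=\phi_0$ and $C'\psi=\psi_0$. Letting $y\to\infty$ in $\det[\phi,\psi](iy)=a(iy)$ gives
\[
\det[C^{-1}e_1,\,C'^{-1}e_2]=1.
\]
Both columns are unit vectors, so $C'^{-1}e_2=C^{-1}e_2$, and $C'=C$. Thus $(\phi_0,\psi_0)$ is equivalent to $(\phi,\psi)$, and $q$ has the prescribed data. \qed

\begin{lem}\label{lem:halfc}
Let $\phi$ be a primitive column on $\HH$ with $1-|\phi(iy)|=O(1/y)$. Then $C\phi=\phi_0$ for some $C\in SU_2$ and some $q\in L^2(-\infty,0)$.
\end{lem}

\begin{proof}
We approximate by hard pulses of step $1/n$. The map
\[
w_n(\xi)=\frac{n+i\xi}{n-i\xi}
\]
sends $\HH$ onto $\DD$ and $in$ to $0$. For large $n$, choose $C_n\in SU_2$ so that $C_n\phi(in)$ is a positive multiple of $e_1$. By Lemma \ref{lem:halfd}, $C_n\phi$ is, in the variable $w_n$, the Jost column of a sequence $\gamma^n$ supported in $j<0$. For this sequence $\prod\kappa_j=|\phi(in)|=1-O(1/n)$, so $\sum_j|\gamma_j^n|^2=O(1/n)$.

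Put $q_n=n\gamma_j^n$ on $[j/n,(j+1)/n)$. These potentials are bounded in $L^2$. Pass to a subsequence along which $q_n\to q$ weakly and $C_n\to C$.

Fix $\xi\in\HH$ and $N>0$. Since $w_n(\xi)=1+2i\xi/n+O(n^{-2})$, both the matrix \eqref{eq:Yd} at $w_n(\xi)$ and the matrix $Y^{q_n}(\frac{j+1}n,\frac jn)$ equal
\[
I+\begin{bmatrix}0&\gamma_j^n\\-(\gamma_j^n)^*&2i\xi/n\end{bmatrix}+O\big(|\gamma_j^n|^2+n^{-2}\big).
\]
All these matrices are contractions. So their products over $-Nn\le j<0$ differ by $O(\sum|\gamma^n_j|^2+N/n)=O(1/n)$. Hence $C_n\phi(\xi)=Y^{q_n}(0,-N)v_n+O(1/n)$ with $|v_n|\le1$.

Lemma \ref{lem:weak} now gives $\det[C\phi,\phi_0^q]=0$, so $C\phi=\lambda\phi_0^q$ by \eqref{eq:prop}. Replacing $q$ by $\lambda^{-2}q$ multiplies the second entry of $\phi_0^q$ by $\lambda^2$. Making this replacement, and replacing $C$ by $\diag(\lambda^{-1},\lambda)C$, removes $\lambda$.
\end{proof}

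Corollary \ref{cor:cont} follows from part (a), Lemma \ref{lem:pairs} and Proposition \ref{pro:forward}(iv). Indeed, $\NN(1)$ is trivial, while distinct nonzero constants give distinct classes when $\theta\neq1$. Theorem \ref{thm:energy} follows from Proposition \ref{pro:forward}(iv), together with \eqref{eq:trace} and \eqref{eq:poisson} in the continuum, and with $a(0)=\theta(0)a_r(0)$ in the discrete case.

\chapter{Pulses with finite rephasing time and applications}

\section{Finite rephasing time and finite duration}

We prove the remaining parts of Theorems \ref{thm:cont} and \ref{thm:disc} together.

\textbf{Proof of part (b):} If $q$ vanishes for $t\ge\rho$, then $\psi_\rho=e_2$ and $\phi_\rho=(a,w^\rho b)^T$. This gives the stated form of $r$. By \eqref{eq:prop} and the normalization, $r$ determines $\phi_\rho$. So it determines $q$, by Corollary \ref{cor:unique}.

Conversely, let $w^\rho r=B/A$. In the discrete case this implies \eqref{eq:szego}, since $\log|A|$ is integrable. An inner divisor of an admissible function is admissible up to a constant, so we may assume that $A$ and $B$ are coprime. Write $A=\theta A_0$ with $A_0$ outer, and put $a=\theta a_r$ and $b=ra$. Then $w^\rho b=a_rB/A_0$ is in $H^\infty$ by Lemma \ref{lem:div}, and it is coprime to $\theta$.

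Therefore $\big((a,w^\rho b)^T,e_2\big)$ is a normalized factorization of $(a,w^\rho b)$, with class $(w^\rho b)/1$. By part (a) and Corollary \ref{cor:unique}, it equals $(\phi_\rho,\psi_\rho)$ for a potential with reflection coefficient $r$. As $\psi_\rho=e_2$, Proposition \ref{pro:forward}(ii) shows that this potential vanishes for $t\ge\rho$. \qed

\textbf{Proof of part (c):} In both cases, the support or degree conditions say that $A$, $B$, $w^TA^*$ and $w^TB^*$ are in $H^\infty$. They are necessary, because for a pulse supported as stated,
\[
Y(\rho,\rho-T)=\begin{bmatrix}A&-w^TB^*\\B&w^TA^*\end{bmatrix}\quad\text{with }(A,B)=(a,w^\rho b).
\]

Conversely, $A\cdot w^TA^*+B\cdot w^TB^*=w^T$, and $A$ is coprime to $w^T$. So $(A,B)^T$ and $\psi=(w^TB^*,A)^T$ are primitive. The pulse of part (b) has $\phi_\rho=(A,B)^T$ and class $B/1$ at time $\rho$. At time $\rho-T$ it therefore has pair $(A,w^{-T}B)$ and class $B/w^T$. But $(e_1,\psi)$ is a normalized factorization of this pair, and it has the same class, because
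\[
w^Te_1-B\psi=A\,(w^TA^*,-B)^T.
\]
Hence $\phi_{\rho-T}=e_1$, and the pulse vanishes for $t<\rho-T$. \qed

\section{Integrable pulses}

Let $\nu\ge1$ be a continuous, even, submultiplicative weight on $\RR$ or $\ZZ$, with $\log\nu(t)=o(|t|)$. The main case is $\nu=1$. Let $\WW$ be the Banach algebra of functions $\lambda+\int F(t)w^t\,dt$, with norm $|\lambda|+\int|F|\nu$. In the discrete case, integrals over time are sums and $\lambda$ is omitted. Put $\WW_+=\WW\cap H^\infty$.

We use the following standard fact \cite{GRS}. The maximal ideal spaces of $\WW$ and $\WW_+$ are $\Lambda$ and $X\cup\Lambda$, with $\infty$ added in the continuum case.

\begin{thm}\label{thm:L1}
A potential of finite energy satisfies $\int|q|\nu<\infty$ if and only if $a,b\in\WW$ and $c=f/1$ for some $f\in\WW_+$ with $b-f\in a\WW$.
\end{thm}

Here $a$ may vanish on $\Lambda$ and may have infinitely many zeros. The discrete theorem with $a$ outer and nonvanishing on $\Lambda$ is due to Mnatsakanyan \cite{Mn}. The condition on $f$ is in the spirit of the regularized data of \cite{Zhou,DS}, and the summation step below is Baxter's, as in \cite{Mn}.

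\begin{proof}
Suppose $\int|q|\nu<\infty$. The $n$th term in the Picard series for $\phi_0$ or $\psi_0$ has norm $O((\int|q|\nu)^n/n!)$ in $\WW$. So these columns are in $\WW_+$, and $a,b\in\WW$. The primitive column $\psi_0$ has no zero in the maximal ideal space, so $\ell\psi_0=1$ for some row $\ell\in\WW_+$.

Put $f=\ell\phi_0$. By \eqref{eq:row}, $\phi_0-f\psi_0=a(\ell_2,-\ell_1)^T$. Since $\phi_0$ is primitive, $f$ is coprime to $\theta$, and $c=f/1$. Multiplying by $\psi_0^\dagger$ gives $b-f\in a\WW$.

Conversely, let $h=(b-f)/a\in\WW$. Let $P_t$ keep the powers $w^u$ with $u\le-t$, and let $\Pi_-$ keep those with $u<0$. Put $h_t=P_th$, so that $\|h_t\|_\WW\to0$ as $t\to+\infty$. For large $t$, the contraction principle solves the Marchenko system
\[
K_t=1+\Pi_-(h_tL_t^*),\qquad L_t=-P_t(h_tK_t^*)
\]
in $\WW$, with $\|K_t-1\|_\WW+\|L_t\|_\WW\to0$. Put
\[
V=\begin{bmatrix}K_t&-w^{-t}L_t^*\\w^tL_t&K_t^*\end{bmatrix},\qquad x=\begin{bmatrix}1\\w^th_t\end{bmatrix}.
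\]
The system shows that $Vx$ and $Ve_2$ are in $H^\infty$. So $\det V=\det[Vx,Ve_2]$ is a real function in $H^\infty$. It is therefore a constant $\delta_t^2>0$.

Let $U$ be the matrix \eqref{eq:U} for $(\phi_t,\psi_t)$. Then $Ue_2=\psi_t$, and
\[
Ux=a^{-1}(\phi_t-w^tf\psi_t)-w^t(h-h_t)\psi_t.
\]
This is in $H^\infty$ by Corollary \ref{cor:unique} and Lemma \ref{lem:div}. Since $\det[x,e_2]=1$, Lemma \ref{lem:frame} gives $U=CV/\delta_t$ with $C\in SU_2$ constant.

In the continuum, $Ue_2$ and $Ve_2$ both tend to $e_2$ at $i\infty$, so $C=I$ and $\delta_t=1$. In the discrete case, $Ux$ and $Vx$ are both positive multiples of $e_1$ at $w=0$. So $C=I$, and $\delta_t^{-1}=\psi_{t,2}(0)=\prod_{j\ge t}\kappa_j$. Thus $\psi_t=\delta_t^{-1}(-w^{-t}L_t^*,K_t^*)^T$, and Proposition \ref{pro:forward}(i) becomes
\[
L_s^*-L_t^*=\int_s^tq(u)w^uK_u^*\,du\qquad\text{or}\qquad\sum_{s\le j<t}\gamma_jw^jK_{j+1}^*.
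\]
Choose $s$ so large that $\|K_u-1\|_\WW\le\frac12$ for $u\ge s$. Taking norms gives
\[
\int_s^t|q|\nu\le\|L_s\|_\WW+\|L_t\|_\WW+\frac12\int_s^t|q|\nu.
\]
Hence $\int_0^\infty|q|\nu<\infty$.

By \eqref{eq:rev}, the reversed potential has data $(a,\epsilon b^*,\epsilon/c)$. We check that these satisfy the same hypothesis. The functions $a$ and $f$ have no common zero in $X$. They have none on $\Lambda$ either, since there $a=0$ forces $|f|=|b|=1$, and in the continuum $a(\infty)=1$. So $ff'\in1+a\WW_+$ for some $f'\in\WW_+$. Modulo $a\WW$ we have $b^*\equiv b^*ff'\equiv b^*bf'\equiv f'$. So $\epsilon f'$ serves for the reversed potential, and $\int_{-\infty}^0|q|\nu<\infty$.
\end{proof}

\begin{cor}\label{cor:L1}
If $\theta$ is a finite Blaschke product and $b/a$ or $b^*/a$ is in $\WW$, then $\int|q|\nu<\infty$, whatever the norming class.
\end{cor}

\begin{proof}
By the Wiener-L\'evy theorem $\log(1+|r|^2)\in\WW$. So $a_r$ is invertible in $\WW$, as is $\theta$, and hence $b\in\WW$. By Proposition \ref{pro:blaschke}, $c=f/1$ for a rational $f\in\WW_+$.
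\end{proof}

The discrete case confirms an expectation stated in \cite{Mn}. The reflection coefficients of \cite{Mag} lie in $\WW$ with $\nu=1$. So for the data considered there our pulses are integrable, and $\TT\omega=\Mb$ holds in the classical sense.

\section{Stability}

\begin{thm}\label{thm:stable}
Let $q_n$ and $q$ have data $(a_n,b_n,c_n)$ and $(a,b,c)$. Then $q_n\to q$ in $L^2$ or $\ell^2$ if and only if both of the following hold:\\
(i) $\|a_n-a\|+\|b_n-b\|\to0$;\\
(ii) one can write $c_n=f_n/g_n$ and $c=f/g$ so that $f_n\to f$ and $g_n\to g$ pointwise in $X$, and $f_n$, $g_n$, $(g_nb_n-f_n)/a_n$ are uniformly bounded on $\Lambda$.
\end{thm}

\begin{proof}
Let $\phi^n,\psi^n$ be the Jost columns of $q_n$ at time $0$. Suppose $q_n\to q$. For fixed $s$ we have $Y^{q_n}(0,s)\to Y^q(0,s)$ pointwise. Also $\|\phi^n-Y^{q_n}(0,s)e_1\|\to0$ as $s\to-\infty$, uniformly in $n$, by Proposition \ref{pro:forward}. So $\phi^n\to\phi_0$ pointwise in $X$. Since $\|\phi^n-e_1\|\to\|\phi_0-e_1\|$, the convergence holds in $L^2$. The same is true of $\psi^n$, and (i) follows.

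By Lemma \ref{lem:generic}, a single row $\ell=(1,\lambda)$ gives representations $c_n=\ell\phi^n/\ell\psi^n$ and $c=\ell\phi_0/\ell\psi_0$. Multiplying \eqref{eq:row} by $(\psi^n)^\dagger$ gives $|g_nb_n-f_n|\le|\ell|\,|a_n|$. This proves (ii).

Conversely, assume (i) and (ii). By (i) the $q_n$ are bounded. With $U_n$ as in \eqref{eq:U}, the columns
\[
\chi^n=a_n^{-1}(g_n\phi^n-f_n\psi^n)=U_n\big(g_n,\;(g_nb_n-f_n)/a_n\big)^T
\]
are uniformly bounded, and they lie in $H^\infty$ by Lemma \ref{lem:div}. Given any subsequence, refine it so that $q_n\to q'$ weakly, and so that $\phi^n,\psi^n,\chi^n$ converge to $\phi,\psi,\chi$ pointwise in $X$ and weak* on $\Lambda$. Then $\phi$ is normalized, $\det[\phi,\psi]=a$, and $g\phi-f\psi=a\chi$.

By (i), the first equation of \eqref{eq:U} passes to the weak* limit, with $U$ formed from $\psi$ as there. Taking determinants gives $|\psi|=1$, so $U\in SU_2$. This $U$ sends the vectors $v_1,v_2,v_3$ from the proof of Theorem \ref{thm:fact} into $H^\infty$. Hence $(\phi,\psi)=(\phi_0,\psi_0)$.

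By Lemma \ref{lem:weak}, \eqref{eq:prop} and \eqref{eq:rev}, these are also the Jost columns of $q'$. So $q'=q$, and $q_n\to q$ weakly. Finally, (i) gives $\|q_n\|_2\to\|q\|_2$ in the continuum, and $\sum_j\log(1+|\gamma_j^n|^2)\to\sum_j\log(1+|\gamma_j|^2)$ in the discrete case. In either case the convergence is in norm.
\end{proof}

\section{The nonlinear Schr\"odinger flow}

The equation $iq_\tau+q_{tt}+2|q|^2q=0$ defines a global flow that is continuous on $L^2(\RR)$ \cite{Tsu} and preserves the Schwartz class. Fix $\tau$, and put $E=e^{4i\xi^2\tau}$.

\begin{thm}
Let $q(\cdot,0)\in L^2(\RR)$ have data $(r,\theta,f/g)$. Then $q(\cdot,\tau)$ has data $(Er,\theta,c')$. Here $c'$ is the only norming class that can be written $f'/g'$ with $(Efg'-f'g)/\theta$ bounded on bounded subsets of $\HH$.
\end{thm}

When $\theta$ is a Blaschke product, this just multiplies the norming data at each zero by $E$.

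\begin{proof}
Let $\Phi(\tau)=[\phi_0,\psi_0]$ be the matrix of Jost columns of $q(\cdot,\tau)$. For Schwartz solutions the Lax pair gives \cite{FT}
\begin{equation}\label{eq:lax}
\Phi(\tau)=Z\,\Phi(0)\diag(e^{2i\xi^2\tau},e^{-2i\xi^2\tau}),
\end{equation}
where $Z$ is entire in $\xi$ and takes values in $SU_2$ on $\RR$.

Approximate $q(\cdot,0)$ in $L^2$ by Schwartz functions $q_n$, with matrices $Z_n$. In operator norm, \eqref{eq:lax} gives $|Z_n|\le2e^{2|\tau||\xi|^2}/|a_n|$ in $\HH$. Also $|Z_n(\xi^*)|=|Z_n(\xi)|$. Fix $y_0>\sup\|q_n\|_2^2$. By subharmonicity and \eqref{eq:young}, for every $y>0$,
\[
-\frac1\pi\int\frac{y_0\log|a_n(x+iy)|}{x^2+y_0^2}\,dx\le-\log|a_n(iy+iy_0)|\le\log2.
\]
So the nonnegative subharmonic functions $\log|Z_n|$ are bounded in $L^1_{\rm loc}(\CC)$, and hence locally bounded. By Montel's theorem and the continuity of the Jost columns proved in Theorem \ref{thm:stable}, equation \eqref{eq:lax} holds for $q$, with $Z$ of the same kind.

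It follows that $a$ is conserved, that $b$ is multiplied by $E$, and that
\[
\Phi(\tau)(g,-Ef)^T=e^{2i\xi^2\tau}Z\,\Phi(0)(g,-f)^T.
\]
The right side is $\theta$ times a function bounded on bounded sets. Applying a row $(1,\lambda)$ from Lemma \ref{lem:generic} gives the required $f'$ and $g'$.

Suppose $f''/g''$ has the same property. Then $F=g(f'g''-f''g')$ is in $H^\infty$, and $F/\theta$ is bounded on bounded subsets of $\HH$. So $F$ vanishes at the zeros of $\theta$ to at least the same orders. Its singular measure also dominates $\sigma$, because the singular part of the local weak limit of $\log|F/\theta|(x+iy)\,dx$ as $y\to0$ cannot have a positive part. Since $\theta$ has no exponential factor, $\theta$ divides $F$. Cancelling $g$ gives $f'/g'=f''/g''$.
\end{proof}

\chapter{Conclusion}

In both the continuum and the discrete theory, pulses of finite energy correspond bijectively to triples $(r,\theta,c)$, where $\log(1+|r|^2)$ is integrable, $\theta$ is an admissible inner function, and $c$ is a norming class. The energy, rephasing time, duration and integrability of a pulse can all be read from its triple.

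We have not addressed two questions. For a pulse that is not integrable, the profile is defined by convergence in $L^2$, and we make no claim about convergence almost everywhere. Also, our inversion is not a numerical algorithm, and a stable version of the recursion of \cite{Mag} for general $\theta$ remains to be found.

\end{document}
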